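\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Ps}{P_{\mathrm s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\title{Conformal Loop Ensemble on the Disk and the Conformal Bootstrap}
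\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Downing, Jacobsen, Nivesvivat, Ribault and Saleur (2026) predicted that the bulk two-point functions of critical loop models on the disk are explicit sums of Virasoro conformal blocks. Jin, Sun and Wu (2026) gave a formal derivation for simple conformal loop ensembles and proposed the same formula in the non-simple regime. We prove the formula for all $\kappa\in(8/3,8)$, with absolute convergence for every position of the two points. As a consequence we obtain the two-point connectivity, normalized by conformal radii, with free and with wired boundary conditions. The proof combines the two martingale equations of a chordal SLE into a heat equation with a non-local boundary condition, whose spectrum produces the blocks. The coefficients are found from the imaginary DOZZ formula and the law of the electrical thickness of the SLE loop.
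\end{abstract}

\section{Introduction}

The conformal loop ensemble $\CLE_\kappa$, $\kappa\in(8/3,8)$, is the proved or conjectured scaling limit of the critical loop model with loop weight $n=-2\cos(4\pi/\kappa)$~\cite{She09,ShW12}. Its loops are simple for $\kappa\le4$. The non-simple regime $\kappa\in(4,8)$ corresponds to the random cluster model. The one-point function on the disk was computed by Schramm, Sheffield and Wilson~\cite{SSW09}, and the three-point function on the sphere by Ang, Cai, Sun and Wu~\cite{ACSWb}. Conformal symmetry reduces each of these to a constant. The two-point function on the disk is the simplest bulk correlation that depends on a modulus.

The conformal bootstrap predicts that this function is an explicit infinite sum of Virasoro conformal blocks~\cite{DJNS26,DJNRS26}. Jin, Sun and Wu~\cite{JSW26} translated the prediction into a statement about CLE and recast it as a contour integral. They derived it for $\kappa<4$ from the conformal field theory of the SLE loop due to Baverez and Jego~\cite{BJ24}. As they explain, their derivation applies a spectral resolution outside the class of functions for which it is known. For $\kappa\in(4,8)$ that theory is not available, and they proposed the formula by analogy.

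In this paper we prove both forms of the prediction for all $\kappa\in(8/3,8)$. The statements are in Sections~\ref{sec:main} and~\ref{sec:conn}. Section~\ref{sec:method} describes the method and related work.

\subsection{The bootstrap formula for the two-point function}\label{sec:main}

Fix $\kappa\in(8/3,8)$ and set
\[
b=\frac2{\sqrt\kappa},\quad Q=b+\frac1b,\quad P_0=\frac12\Big(\frac1b-b\Big),\quad
\Delta(P)=P^2-P_0^2,\quad y(P)=\frac{\cos(2\pi bP)}{\cos(2\pi bP_0)}.
\]
The central charge is $1-24P_0^2$, and the one-arm exponent is $\alpha=2\Delta(\frac1{4b})=\frac{(8-\kappa)(3\kappa-8)}{32\kappa}$.

A loop $\eta$ \emph{surrounds} a point $z\notin\eta$ if its winding number about $z$ is nonzero. We write $\CR(\eta,z)$ for the conformal radius, seen from $z$, of the complementary component of $\eta$ containing $z$. Consider a nested $\CLE_\kappa$ in the unit disk $\D$ and the points $z_1=0$ and $z_2=r\in(0,1)$. Let $N$ be the number of loops surrounding both points. Let $\eta_i$ be the outermost loop surrounding $z_i$ but not the other point. For $y\in\C$ and $\lambda_1,\lambda_2>-\alpha$, define
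\begin{equation}\label{eq:G}
G_y(r)=\E[X],\qquad X=y^N\,\CR(\eta_1,z_1)^{\lambda_1}\,\CR(\eta_2,z_2)^{\lambda_2}.
\end{equation}
Conformal covariance reduces any two points in a simply connected domain to this case. Choose $P_i$ so that $\Delta_i:=-\lambda_i/2$ equals $\Delta(P_i)$. In the language of the loop model, \eqref{eq:G} gives weight $ny$ to loops around both points and weight $2\cos(2\pi bP_i)$ to loops around $z_i$ only~\cite[Section 1.1]{JSW26}.

Let $q=e^{-\pi K'/K}$ be the nome of the elliptic modulus $r$. The Virasoro block with internal weight $\Delta(P)$ and external weights $\Delta_1,\Delta_2,\Delta_2,\Delta_1$ is a series
\begin{equation}\label{eq:block}
\cF_P(r^2)=(16q)^{\Delta(P)-\Delta_1-\Delta_2}\sum_{n\ge0}B_n(P)\,q^n,\qquad B_0=1;
\end{equation}
see Section~\ref{sec:blocks}. Let $\Gamma_b$ be the double gamma function. Signs $\pm$ in its argument denote a product over all choices. Set
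\begin{equation}\label{eq:D}
D^\circ(P)=\frac{\Gamma_b(b)^2\,\Gamma_b(\frac1b)}{\Gamma_b(2b-\frac1b)}\cdot
\frac{\Gamma_b(b\pm2P_1)\,\Gamma_b(b\pm2P_2)\,\Gamma_b(\frac1b\pm2P)}{\Gamma_b(\frac Q2\pm P_1\pm P_2\pm P)},
\qquad D(P)=\frac{D^\circ(P)}{y(P_1)\,y(P_2)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\kappa\in(8/3,8)$, $\lambda_1,\lambda_2>-\alpha$ and $r\in(0,1)$. The series \eqref{eq:block} converges for $P\notin\R$. Let $\Ps\in\C$ and $y=y(\Ps)$. Then $X$ is integrable, and for every $\Lambda>|\Im\Ps|$,
\begin{equation}\label{eq:integral}
G_y(r)=-ib\int_{\R+i\Lambda}\frac{\sin(2\pi bP)}{\cos(2\pi bP)-\cos(2\pi b\Ps)}\,D(P)\,\cF_P(r^2)\,dP.
\end{equation}
Moreover, for every non-real $\Ps$ and almost every real $\Ps$,
\begin{equation}\label{eq:sum}
G_y(r)=\sum_{k\in\Z}D(\Ps+k/b)\,\cF_{\Ps+k/b}(r^2).
\end{equation}
The integral and the sum converge absolutely.
\end{theorem}

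By \eqref{eq:sine} below, \eqref{eq:integral} and \eqref{eq:sum} are the two formulas of~\cite[Section 1.1]{JSW26}. The second is the prediction of~\cite{DJNRS26}. Some real $\Ps$ must be excluded from \eqref{eq:sum}, because its terms have poles on the real line.

\subsection{The two-point connectivity}\label{sec:conn}

Both $\eta_1$ and $\eta_2$ are holes of the cluster lying inside the $N$th loop, or of the boundary cluster if $N=0$. As $\lambda_1,\lambda_2\downarrow-\alpha$, the expectation \eqref{eq:G} diverges and concentrates on the event that this cluster comes close to both points. In the loop model, this limit forbids loops that separate the points. We therefore define
\[
G^{\rm conn}_y(r)=\lim_{\lambda_1,\lambda_2\downarrow-\alpha}y(P_1)\,y(P_2)\,G_y(r).
\]
Nested clusters alternate between primal and dual. Hence the connectivity is $\frac12(G^{\rm conn}_1+G^{\rm conn}_{-1})$ for wired boundary conditions and $\frac12(G^{\rm conn}_1-G^{\rm conn}_{-1})$ for free ones. These are the cases considered in~\cite{DJNS26}. Write $P_{j,k}=\frac12(jb-k/b)$.

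\begin{theorem}\label{thm:conn}
For $\kappa\in(8/3,8)$ and $y\in\C$, the limit $G^{\rm conn}_y$ exists. It satisfies \eqref{eq:integral} and \eqref{eq:sum}, for the same values of $\Ps$, with $P_1=P_2=\frac1{4b}$ and $D^\circ$ in place of $D$. If $\kappa$ is irrational and not a Liouville number, then also
\[
G^{\rm conn}_1(r)=\sum_{l=1,3,5,\dots}D^\circ(P_{1,l})\,\cF_{P_{1,l}}(r^2),\qquad
G^{\rm conn}_{-1}(r)=\sum_{l=2,4,6,\dots}D^\circ(P_{1,l})\,\cF_{P_{1,l}}(r^2).
\]
\end{theorem}

\subsection{A heat equation for two boundary points}\label{sec:method}

We first add a chordal $\SLE_\kappa$ between two boundary points and count it as one more loop. By reversibility, the resulting expectation solves one differential equation for each endpoint. Each equation is degenerate, but in elliptic coordinates their average is a heat equation with a bounded potential. When the endpoints merge, the solution tends to $G_y$ or to $yG_y$, according to the side on which they merge. This is a non-local boundary condition.

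We then take $\Ps$ non-real. The eigenvalues $2\Delta(\Ps+k/b)$ now have distinct imaginary parts, so they cannot resonate with one another, even for rational $\kappa$. A Laplace transform gives a convergent expansion in blocks. Its coefficients turn out to be the values at $\Ps+k/b$ of a single holomorphic function. It is therefore enough to find the leading coefficient for large positive $y$. We do this by summing over the loops of the full-plane CLE, using two formulas that were proved through Liouville quantum gravity in~\cite{ACSWa,ACSWb}.

Several ingredients come from earlier work. That the coefficient combines the three-point constant with the electrical thickness was observed in~\cite{JSW26}. The shifted contour in \eqref{eq:integral} goes back to~\cite{RS15}. A reflecting boundary condition for SLE observables was used in~\cite{LSW02,SSW09}. The elliptic form of the BPZ equation with one degenerate field appears in~\cite{FLNO09}, and the Laplace transform method for evolution equations is classical~\cite{AN63}.

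Among related results, Cai~\cite{Cai26} computed boundary four-point connectivities of CLE. For $\kappa=4$, expansions of the type \eqref{eq:sum} arise from isomonodromic tau functions~\cite{Dub19,GIL12}. Le Floch~\cite{LeF26} proves convergence of torus blocks by other means. The recent preprint~\cite{CB26} studies the bootstrap for CLE through the conformal welding of simple SLE loops. We have seen only excerpts of it, and our case $\kappa\le4$ may overlap with its results.

\subsection{Outlook and further questions}

\begin{enumerate}
\item We define the connectivity through conformal radii. We expect it to agree, up to a constant, with the Green function of the Miller--Schoug measure~\cite{MSc22} and with the lattice scaling limits. We do not prove these identifications.
\item Theorem~\ref{thm:main} is the expansion in the bulk channel. The expansion in the boundary channel corresponds to the short-time behavior of our heat equation, which we do not study.
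\end{enumerate}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects background. Section~\ref{sec:reduction} reduces both theorems to the existence of a block expansion and the evaluation of its coefficients. We derive the heat equation in Section~\ref{sec:heat}, prove the expansion in Section~\ref{sec:expansion}, and evaluate the coefficients in Section~\ref{sec:coefficient}.

\section{Background and preliminary results}\label{sec:prelim}

\subsection{CLE with a wired arc}\label{sec:CLE}

Let $\eta$ be the outermost loop around $0$ of a $\CLE_\kappa$ in $\D$. Given $\eta$, the components that it surrounds carry independent copies of $\CLE_\kappa$. By~\cite{SSW09},
\begin{equation}\label{eq:SSW}
m(\lambda):=\E[\CR(\eta,0)^\lambda]=1/y(P)\qquad\text{for }\lambda=-2\Delta(P)>-\alpha.
\end{equation}

Let $I$ be an arc of $\partial\D$. The \emph{ensemble with wired arc $I$} consists of a chordal $\SLE_\kappa$ curve $\gamma$ between the endpoints of $I$, and independent nested $\CLE_\kappa$'s in the components of $\D\setminus\gamma$. We count $\gamma\cup I$ as a loop. The direction of $\gamma$ does not matter, by reversibility~\cite{Zha08,MS16}.

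The $\CLE_\kappa$ can be explored by a radial $\SLE_\kappa(\kappa-6)$ from $1$ to $0$. We use a version that is symmetric under reflection. This is the side-swapping process if $\kappa\le4$, and a fair mixture of the two one-sided processes if $\kappa>4$. Its Loewner maps $g_t$, driving angle $W$ and force point angle $U$ satisfy
\begin{equation}\label{eq:SDE}
\partial_tg_t=g_t\frac{e^{iW}+g_t}{e^{iW}-g_t},\quad
dW=\sqrt\kappa\,dB+\frac{\kappa-6}2\cot\frac{W-U}2\,dt,\quad dU=-\cot\frac{W-U}2\,dt,
\end{equation}
with principal values if $\kappa\le4$. Let $T$ be the first time that $|W-U|=\eps<2\pi$. We use the following Markov property~\cite{She09,ShW12,MSW17,MW18}. Given the exploration up to $T$, the image under $g_T$ of the remaining configuration is the ensemble whose wired arc is the arc of length $\eps$ between $e^{iU_T}$ and $e^{iW_T}$. Its chordal curve completes the current loop, and no loop explored earlier surrounds a point of $g_T^{-1}(\D)$. Before it disconnects $0$ from its target, chordal $\SLE_\kappa$ also follows \eqref{eq:SDE}, with $e^{iU}$ the image of the target~\cite{ScW05}.

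\subsection{Two exact formulas on the sphere}

The full-plane $\CLE_\kappa$ is M\"obius invariant~\cite{KW16,GMQ21}. If a loop is chosen from the counting measure, then given this loop its complementary components carry independent $\CLE_\kappa$'s; see~\cite{KW16} and~\cite[Section 7.2]{ACSWa}. Put $\CR(\eta,\infty)=\CR(1/\eta,0)$. The intensity measure of the loops surrounding $0$ is a constant times the product of $dR/R$ and a probability measure on shapes, where $R=\CR(\eta,0)$. The \emph{electrical thickness} of the shape is $\vartheta=-\log\CR(\eta,0)-\log\CR(\eta,\infty)\ge0$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{ACSWa}}]\label{thm:KW}
There is a constant $C_\kappa$ such that $\E[e^{-\lambda\vartheta}]=C_\kappa P/\sin(2\pi P/b)$ whenever $\lambda=-2\Delta(P)>\frac\kappa8-1$.
\end{theorem}

Let $(z_1,z_2,z_3)=(0,1,\infty)$. Among the loops separating $z_i$ from the other two points, let $\eta_i$ be the outermost one as seen from $z_i$. Set $M(\lambda_1,\lambda_2,\lambda_3)=\E[\prod_i\CR(\eta_i,z_i)^{\lambda_i}]$. We need only the following factorized form of the imaginary DOZZ formula.

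\begin{theorem}[{\cite[Theorem 1.5 and Lemma 8.1]{ACSWb}}]\label{thm:DOZZ}
There is a function $\ell$ such that, for $\lambda_i=-2\Delta(P_i)\in(-\alpha,0)$,
\[
M(\lambda_1,\lambda_2,\lambda_3)=\frac{\ell(\lambda_1)\,\ell(\lambda_2)\,\ell(\lambda_3)}{\Gamma_b(\frac Q2\pm P_1\pm P_2\pm P_3)}<\infty.
\]
\end{theorem}

By the Koebe quarter theorem the three conformal radii are at most $4$. Hence $M$ is holomorphic on $\{\Re\lambda_i>-\alpha\}$, and the identity extends to this set with $\ell$ meromorphic.

\subsection{Conformal blocks and the double gamma function}\label{sec:blocks}

For $P\notin\R$, the Verma module of highest weight $\Delta=\Delta(P)$ is irreducible. Let $\langle\cdot,\cdot\rangle$ be its Shapovalov form and $\mathsf w_0$ its normalized highest weight vector. Define $\mathsf w_n$ at level $n$ by
\[
L_k\mathsf w_n=(\Delta+n-k+k\Delta_2-\Delta_1)\,\mathsf w_{n-k},\qquad 1\le k\le n.
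\]
The block is the formal series $\cF_P(x)=x^{\Delta-\Delta_1-\Delta_2}\sum_n\langle\mathsf w_n,\mathsf w_n\rangle x^n$~\cite{BPZ84}. Substituting $x=r^2=16q(1+O(q))$ gives \eqref{eq:block}.

\begin{lemma}\label{lem:rational}
The coefficient $B_n$ is even in $P$ and is a polynomial of degree at most $2n$ in $(\lambda_1,\lambda_2)$. The product $B_n(P)\prod_{j,k\ge1,\ jk\le n}(P^2-P_{j,k}^2)$ is a polynomial in $P$.
\end{lemma}
\begin{proof}
The first two claims follow from the definition. Suppose $b^2$ is irrational. By the Kac formula, the Gram determinant at level $n$ vanishes only at the weights $\Delta(P_{j,k})$ with $jk\le n$, and its order of vanishing equals the corank of the Gram matrix. So the inverse matrix has simple poles. Rational $b^2$ follow by continuity.
\end{proof}

The function $\Gamma_b$ has no zeros, has poles at $-jb-k/b$ for $j,k\ge0$, and satisfies
\[
\Gamma_b(z+b)=\sqrt{2\pi}\,b^{bz-1/2}\,\Gamma_b(z)/\Gamma(bz),
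\]
together with the same equation with $b$ replaced by $1/b$. Consequently
\begin{equation}\label{eq:sine}
\frac{\Gamma_b(b\pm2P)}{\sin(2\pi bP)}=\frac{\Gamma_b(\frac1b\pm2P)}{\sin(2\pi P/b)}=-4P\,\Gamma_b(\pm2P).
\end{equation}

\begin{lemma}\label{lem:stirling}
Let $P$ range over a horizontal strip, and let $(P_1,P_2)$ range over a compact set on which $\Gamma_b(b\pm2P_i)$ is finite. If $P$ is at distance at least $d\in(0,1]$ from the poles of $\Gamma_b(\frac1b\pm2P)$, then
\[
|16^{P^2}D^\circ(P)|\le\big((2+|P|)/d\big)^{C(1+|P|)}.
\]
If $\Im P\ge|\Im P_1|+|\Im P_2|+1$, then $|16^{P^2}D^\circ(P)|\ge(2+|P|)^{-C(1+|P|)}$.
\end{lemma}
\begin{proof}
Iterate the shift equation $O(|z|)$ times, and use Stirling's formula and the reflection formula. For large $z$ in a horizontal strip, this gives
\[
\log|\Gamma_b(z)|=-\tfrac12|z|^2\big(\log|z|-\tfrac32\big)+O(|z|\log|z|)+\sum_p\log\frac1{|z-p|}.
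\]
The sum runs over the $O(|z|)$ poles within distance $1$ of $z$, with multiplicity, and is nonnegative. In \eqref{eq:D} the main terms add up to $-|P|^2\log16$.
\end{proof}

\section{Reduction to a block expansion}\label{sec:reduction}

The main theorems follow from three propositions.

\begin{proposition}\label{prop:expansion}
Let $\lambda_1,\lambda_2\ge0$. There is a holomorphic function $c$ on $\{\Im P>0\}$ with the following properties. For all $\eps,\Lambda,L>0$, there is $C$ such that
\begin{equation}\label{eq:cB}
|c(P)\,16^{P^2}B_n(P)|\le Ce^{\eps(n+|P|^2)}\qquad\text{for }\Im P=\Lambda,\ n\ge0,\ \lambda_1,\lambda_2\in[0,L].
\end{equation}
Moreover, $G_{y(P)}(r)=\sum_{k\in\Z}c(P+k/b)\,\cF_{P+k/b}(r^2)$ for all $r\in(0,1)$, as a double series in $k$ and $n$.
\end{proposition}

\begin{proposition}\label{prop:coefficient}
In Proposition~\ref{prop:expansion} we have $c=D$.
\end{proposition}

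\begin{proposition}\label{prop:blocks}
Let $\eps>0$, let $(\lambda_1,\lambda_2)$ range over a compact subset of $\C^2$, and let $P$ range over a horizontal strip. If $P$ is at distance at least $d\in(0,1]$ from the points $\pm P_{j,k}$ with $j,k\ge1$ and $jk\le n$, then $|B_n(P)|\le Ce^{\eps(n+|P|^2)}d^{-C\sqrt n}$.
\end{proposition}

We postpone Propositions~\ref{prop:expansion} and~\ref{prop:coefficient} to Sections~\ref{sec:expansion} and~\ref{sec:coefficient}.

\begin{proof}[Proof of Proposition~\ref{prop:blocks} given Propositions~\ref{prop:expansion} and~\ref{prop:coefficient}]
Take $L$ large, and then $\Lambda$ large depending on $L$. By \eqref{eq:cB} and the lower bound in Lemma~\ref{lem:stirling}, we have $|B_n(P)|\le Ce^{\eps(n+|P|^2)/4}$ for $\Im P=\Lambda$ and $\lambda_i\in[0,L]$. By the Bernstein--Walsh inequality, a polynomial of degree $2n$ that is bounded by $1$ on $[0,L]$ is bounded by $e^{O(n/\sqrt L)}$ on a fixed compact set. Apply this to each $\lambda_i$ and use evenness in $P$. We get $|B_n(P)|\le Ce^{\eps(n+|P|^2)/2}$ for $\Im P=\pm\Lambda$ and $(\lambda_1,\lambda_2)$ in the given compact set.

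Let $\Theta_n(P)=\prod_p\tanh\frac{\pi(P-p)}{4\Lambda}$, where $p$ runs over the points $\pm P_{j,k}$ with $jk\le n$, with multiplicity. Then $|\Theta_n|\le1$ for $|\Im P|\le\Lambda$. By Lemma~\ref{lem:rational}, the function $B_n\Theta_ne^{-\eps P^2/2}$ is holomorphic in this strip and vanishes at infinity. The maximum principle bounds it by $Ce^{\eps n/2}$. Since $\min(j,k)\le\sqrt n$, each unit interval contains $O(\sqrt n)$ of the points $p$. Hence $|\Theta_n(P)|\ge(d/C)^{C\sqrt n}$, and the claim follows.
\end{proof}

Fix $q\in(0,1)$ and set $T_n(P)=D^\circ(P)(16q)^{P^2}B_n(P)q^n$. Lemma~\ref{lem:stirling} and Proposition~\ref{prop:blocks} give
\begin{equation}\label{eq:term}
|T_n(P)|\le Cq^{(n+|P|^2)/2}\,d^{-C(1+\sqrt n+|P|)}
\end{equation}
in horizontal strips. Here $d\le1$ is any lower bound for the distance from $P$ to the points $P_{j,k}$ with $|j|,|k|\le C(1+n+|P|)$. The bound is locally uniform in $\lambda_i\in\C\setminus(-\infty,-\alpha)$. Indeed, the poles of $\Gamma_b(b\pm2P_i)$ are real and satisfy $|P_i|\ge\frac b2>\frac1{4b}$.

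\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:blocks} gives the convergence of \eqref{eq:block}. Let $\Ps\notin\R$; by evenness we may take $\Im\Ps>0$. For $\lambda_i\ge0$, formula \eqref{eq:sum} is Propositions~\ref{prop:expansion} and~\ref{prop:coefficient}. By \eqref{eq:term}, its right side is holomorphic on $\{\Re\lambda_i>-\alpha\}$.

Take $\Ps\in i\R$, so that $y$ is positive and as large as we like, and set $\lambda_1=\lambda_2=\lambda$. Then $G_y$, as a function of $\lambda$, is the Laplace transform of a finite positive measure on $[0,\infty)$. By Landau's theorem it is singular at its abscissa of convergence, so this abscissa is at most $-\alpha$. Both conformal radii are at most $1$. Hence $X$ is integrable for all $y\in\C$ and $\lambda_i>-\alpha$, and $G_y$ is entire in $y$. Analytic continuation extends \eqref{eq:sum} to $\lambda_i>-\alpha$.

As $P$ runs through $i\Lambda+[0,1/b]$, the point $y(P)$ runs once clockwise around an ellipse enclosing $y(\Ps)$. Inserting \eqref{eq:sum} into Cauchy's formula on this ellipse gives \eqref{eq:integral}.

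Finally, by the Borel--Cantelli lemma, almost every real $\Ps$ satisfies $|\Ps-P_{j,k}|\ge C^{-1}(1+|j|+|k|)^{-3}$ for all $j,k\in\Z$. For such $\Ps$, the estimate \eqref{eq:term} lets us pass to the limit in \eqref{eq:sum} along $\Ps+i\delta$ as $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
The first assertion follows from Theorem~\ref{thm:main}, \eqref{eq:term} and dominated convergence. In particular $G^{\rm conn}_y$ is continuous in $y$. Note that $y(P_{1,l})=(-1)^{l+1}$.

Let $b^2$ be irrational and $P_1=P_2=\frac1{4b}$. For $l\le0$, the coefficient $B_n$ is regular at $P_{1,l}$ and $D^\circ$ vanishes there. Indeed, the numerator and denominator in \eqref{eq:D} have poles of orders $1$ and $2$ if $l<0$, and of orders $0$ and $1$ if $l=0$. For $l\ge1$, the function $D^\circ$ is regular at $P_{1,l}$. By the fusion rule, the residue of $B_n$ at this point contains the factors $P_1\pm P_2+\frac j{2b}$ for $j=1-l,3-l,\dots,l-1$~\cite{Zam87}, and one of them is zero. So $T_n$ is holomorphic at every $P_{1,l}$.

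If $b^2$ is not a Liouville number, distinct points $P_{j,k}$ with $|j|,|k|\le J$ are at least $C^{-1}J^{-C}$ apart. The maximum principle on a small disk around $P_{1,l}$ then gives \eqref{eq:term} on the segment $P_{1,l}+i[0,1]$, with $d=(2+n+|l|)^{-C}$. We conclude by dominated convergence as before.
\end{proof}

\section{The heat equation}\label{sec:heat}

From now on $\lambda_1,\lambda_2\ge0$, and all bounds are locally uniform in $y,\lambda_1,\lambda_2$. For $0<v_2-v_1<2\pi$, let $(1-r^2)^{\lambda_2}f(r,v_1,v_2)$ be the expectation of $X$ in the ensemble with wired arc $\{e^{iv}:v_1\le v\le v_2\}$. Put
\[
g(r)=(1-r^2)^{-\lambda_2}G_y(r),\qquad\theta=v_2-v_1,\qquad\varphi=\tfrac12(v_1+v_2),\qquad w(\theta)=|\sin(\theta/2)|^{2-8/\kappa}.
\]
Both $w$ and $1/w$ are integrable on $(0,2\pi)$, because $8/3<\kappa<8$.

\subsection{The two martingale equations}

\begin{lemma}\label{lem:moment}
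For every $Y\ge1$ there are $C,\beta>0$ such that $\E[Y^N]\le Cr^{-\beta}$ for all $r\in(0,1)$, with or without a wired arc.
\end{lemma}
\begin{proof}
Let $\Omega_l$ be the component containing $0$ of the complement of the $l$th loop around $0$. As long as $r\in\Omega_l$, define $r_l$ by requiring $(\Omega_l,0,r)$ to be conformally equivalent to $(\D,0,r_l)$. This is a killed Markov chain that survives at least $N-1$ steps. Let $k(r)=r/(1-r)^2$. Pick's inequality for bounded univalent functions gives $k(r)\le\CR(\Omega_1,0)\,k(r_1)$. Also $p(r):=\mathbb P[r\in\Omega_1]$ tends to $0$ as $r\to1$, since a.s.\ no loop passes through $1$.

Choose $\beta$ with $Ym(\beta)\le\frac14$. Then choose $C_1$ with $Yp(r)\le\frac12+\frac14C_1k(r)^{-\beta}$ for all $r$. The function $\Phi=1+C_1k^{-\beta}$ satisfies $Y\,\E[\Phi(r_1);r\in\Omega_1]\le\frac12\Phi(r)$. Hence $Y^l\,\mathbb P[r\in\Omega_l]\le2^{-l}\Phi(r)$, which gives the bound. With a wired arc, condition on $\gamma$. It adds at most one loop and can only increase the hyperbolic distance between the points.
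\end{proof}

Let $a(v)=|e^{iv}-r|^2/(1-r^2)$. Write $a_j=a(v_j)$, $a_j'=a'(v_j)$, $\partial_j=\partial_{v_j}$ and $c_{jk}=\cot\frac{v_j-v_k}2$.

\begin{lemma}\label{lem:BPZ}
The functions $f$ and $g$ are continuous, entire in $y$, and bounded by $Cr^{-\beta}$. We have $f\to g$ as $\theta\to0$ and $f\to yg$ as $\theta\to2\pi$. For $\{j,k\}=\{1,2\}$, in the sense of distributions,
\begin{equation}\label{eq:BPZ}
r\partial_rf+a_j\Big(\frac\kappa2\partial_j^2+\frac{\kappa-6}2c_{jk}\partial_j+c_{kj}\partial_k\Big)f+a_j'(\partial_1+\partial_2)f-\Big(\lambda_1a_j+\frac{\lambda_2}{a_j}\Big)f=0.
\end{equation}
\end{lemma}
\begin{proof}
Since $|X|\le|y|^N(1-r^2)^{\lambda_2}$, Lemma~\ref{lem:moment} gives the bound, the analyticity in $y$, and uniform integrability. A M\"obius map fixes the arc, and $X$ is a.s.\ continuous at any given pair of points. This gives continuity. As $\theta$ tends to $0$ or $2\pi$, the diameter of $\gamma$ tends to $0$ in probability. The large component of $\D\setminus\gamma$ is surrounded by $\gamma\cup I$ only in the second case. This gives the two limits.

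Grow $\gamma$ from $e^{iv_j}$ as in \eqref{eq:SDE}, and measure angles from the image of $z_2$. The logarithm of this image moves at speed
\[
\frac{e^{iv_j}+r}{e^{iv_j}-r}=\frac{1-ia_j'}{a_j}.
\]
The conformal radii $R_1,R_2$ of the remaining domain seen from $z_1,z_2$ satisfy $d\log R_1=-dt$ and $d\log R_2=-a_j^{-2}dt$. By the domain Markov property, $R_1^{\lambda_1}R_2^{\lambda_2}f$ is a local martingale. A continuous martingale observable is annihilated by the generator in the sense of distributions~\cite{Dub15,KV26}. Multiplying the generator by $a_j$ gives \eqref{eq:BPZ}.
\end{proof}

We have the identity $(a_k-a_j)c_{jk}=-(a_j'+a_k')$. So the average of the two equations \eqref{eq:BPZ} is
\begin{equation}\label{eq:average}
\cL f:=r\partial_rf+\frac\kappa4\sum_ja_j\,w^{-1}\partial_j(w\,\partial_jf)-\frac12\sum_j\Big(\lambda_1a_j+\frac{\lambda_2}{a_j}\Big)f=0.
\end{equation}
This equation is parabolic, so $f$ is smooth. The difference of the two equations contains no $r$-derivative. At $r=0$ its operator is
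\begin{equation}\label{eq:difference}
\cD_0=\Big(\kappa\,\partial_\theta+\frac{\kappa-8}2\cot\frac\theta2\Big)\partial_\varphi.
\end{equation}

\subsection{The reflecting boundary condition}

Let $\cL^*$ be the formal adjoint of $\cL$ for the measure $w\,dr\,d\varphi\,d\theta$.

\begin{lemma}\label{lem:neumann}
Let $\psi(r,\varphi,\theta)$ be smooth and even in $\theta$, with compact support in $\{0<r<1,\ |\theta|<1\}$. Then $\int_{\theta>0}f\,(\cL^*\psi)\,w\,dr\,d\varphi\,d\theta=0$.
\end{lemma}
\begin{proof}
We first show that for every smooth compactly supported $\chi(r,\varphi)$,
\begin{equation}\label{eq:flat}
\iint\chi\,(f-g)\,dr\,d\varphi=O(\theta^2)\qquad\text{as }\theta\to0.
\end{equation}
Run the exploration of Section~\ref{sec:CLE} until the time $T$, and put $\omega=(W_T+U_T)/2$. The diffusion $|W-U|$ has scale density $1/w$ and speed density proportional to $w$. Its mean hitting time of $\eps$ is thus $O(\eps^2)$ from every point of $[0,\eps]$, and so $\E[T^2]=O(\eps^4)$.

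We also have $\E[\omega^2]=O(\eps^2)$. If $\kappa\ne4$, this is because $U$ is a linear combination of $W-U$ and $B$. If $\kappa=4$, then $W-U=2B$, and It\^o's formula gives $U_T=-\Phi(2B_T)+2\int_0^T\Phi'(2B)\,dB$, where $\Phi(x)=\int_0^x\log\big|\sin\frac u2/\sin\frac\eps2\big|\,du$. Both terms are $O(\eps)$ in $L^2$.

Now let the second point be $z=re^{-i\varphi}$, and regard $\chi$ as a function of $z$. Let $F_\eps(z)$ be the expectation of $X$ when the wired arc has length $\eps$ and is centered at $1$. Fix $t_0$ small. On $\{T\le t_0\}$ we have $g_T(z)=z+O(T)$ near the support of $\chi$, and the conditional expectation of $X$ is
\[
|g_T'(0)|^{-\lambda_1}\,|g_T'(z)|^{-\lambda_2}\,F_\eps\big(e^{-i\omega}g_T(z)\big).
\]
Integrate this against $\chi$ and change variables. The result is
\[
\int F_\eps(z)\big(\chi(e^{i\omega}z)+O(T)\big)\,d^2z=\int F_\eps\,(\chi-\omega\,\partial_\varphi\chi)\,d^2z+O(T+\omega^2).
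\]
Reflection symmetry gives $\E[\omega;T\le t_0]=0$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:moment}, the event $\{T>t_0\}$ contributes $O(\eps^2)$. This proves \eqref{eq:flat}.

Let $\xi$ be an even bump function that is supported in $[-1,1]$ and equals $1$ near $0$. Put $\xi_\eps(\theta)=\xi(\theta/\eps)$. By \eqref{eq:average}, replacing $\psi$ with $\psi\xi_\eps$ does not change the integral in the lemma. Since $\psi$ is symmetric in $(v_1,v_2)$, we have $\partial_2(a_2\psi)-\partial_1(a_1\psi)=O(\theta)$. Similarly, $\frac\kappa4(a_1+a_2)\psi=\chi(r,\varphi)+O(\theta^2)$ for some smooth $\chi$. Therefore
\[
\cL^*(\psi\xi_\eps)=\chi\,w^{-1}(w\xi_\eps')'+O(1)\mathbf 1_{\theta\le\eps}.
\]
As $\int_0^1(w\xi_\eps')'\,d\theta=0$, the estimate \eqref{eq:flat} shows that the integral is $O(\int_0^\eps w)$. This tends to $0$.
\end{proof}

\subsection{Elliptic coordinates}

Set $\rho=\sqrt q=e^{-t}$ and $u=\frac\pi{2K}\int_0^v|e^{ix}-r|^{-1}dx$. The map $v\mapsto u$ is a diffeomorphism of the circle, which we apply to both $v_1$ and $v_2$. In the coordinates $(u_1,u_2)$ we again write $\theta$ for the difference and $\varphi$ for the midpoint. Let
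\[
A=-\frac\kappa2\,w^{-1}\partial_\theta(w\,\partial_\theta),\qquad\cA=A-\frac\kappa8\,\partial_\varphi^2.
\]
Call a function of $(\rho,u_1,u_2)$ \emph{regular} if it extends holomorphically to $|\rho|<1$ with values in the smooth functions on the torus.

\begin{lemma}\label{lem:elliptic}
There are regular functions $S$ and $V$, symmetric in $(u_1,u_2)$ and vanishing at $\rho=0$, such that $H=\rho^{-\lambda_1-\lambda_2}e^Sf$ solves
\begin{equation}\label{eq:heat}
\partial_tH=-\cA H+VH\qquad\text{for }t>0,\ 0<\theta<2\pi.
\end{equation}
\end{lemma}
\begin{proof}
With $\xi=e^{iu}$, the inverse change of variables is given by the Jacobi product
\[
e^{iv}=\xi\prod_{n\ge0}\left(\frac{(1+\rho^{4n+1}/\xi)(1+\rho^{4n+3}\xi)}{(1+\rho^{4n+1}\xi)(1+\rho^{4n+3}/\xi)}\right)^2.
\]
For complex $\rho$ with $0<|\rho|<1$, this is an elliptic function of order two on $\C^*/\rho^{4\Z}$, invariant under $\xi\mapsto\rho^2/\xi$. It is therefore injective on the annulus $|\rho|<|\xi|<1/|\rho|$, where it has no zeros or poles. Hence $v-u$, $\log\partial_uv$ and $\log\frac{w(v_2-v_1)}{w(u_2-u_1)}$ are regular. Also $K$ and $1-r^2$ are holomorphic and nonzero for $|\rho|<1$.

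The formula for the derivative of the nome gives
\[
r\partial_r\log\rho=\frac{\pi^2}{4K^2(1-r^2)}=a(v)\,(\partial_vu)^2.
\]
In particular $a$ and $1/a$ are regular. Divide \eqref{eq:average} by this quantity. The change of variables adds the drift $\mathsf d(u_j)$ in each coordinate, where $\mathsf d=-(\rho\,\partial_\rho v+\frac\kappa4\partial_u^2v)/\partial_uv$ is odd and periodic in $u$. Put
\[
S=\frac12\log\frac{w(v_2-v_1)}{w(u_2-u_1)}+\frac2\kappa\sum_j\int_0^{u_j}\mathsf d(u)\,du.
\]
The equation becomes $\partial_tf=\frac\kappa4(we^{2S})^{-1}\nabla\cdot(we^{2S}\nabla f)-V^\circ f$, where $w=w(u_2-u_1)$. Here $V^\circ$ is regular and symmetric, and equals $\lambda_1+\lambda_2$ at $\rho=0$. So \eqref{eq:heat} holds with
\[
V=\lambda_1+\lambda_2-V^\circ+\partial_tS-\tfrac\kappa4\big(\nabla\cdot\nabla S+\nabla S\cdot\nabla S+\nabla\log w\cdot\nabla S\big).
\]
The last term is a multiple of $\cot(\theta/2)(\partial_{u_2}S-\partial_{u_1}S)$. It is regular because $S$ is symmetric.
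\end{proof}

By Lemma~\ref{lem:BPZ}, the boundary values of $H(t,\varphi,\theta)$ satisfy
\begin{equation}\label{eq:bc}
H(t,\varphi,2\pi)=y\,H(t,\varphi+\pi,0).
\end{equation}
The transformation preserves the class of smooth symmetric test functions near the diagonal. Thus Lemma~\ref{lem:neumann} also holds for $H$ and the equation \eqref{eq:heat}.

\section{The block expansion: proof of Proposition~\ref{prop:expansion}}\label{sec:expansion}

Fix $P$ with $\Im P=\Lambda>0$ and let $y=y(P)$. Since $y$ has period $1/b$, we may assume that $\Re P\in[0,1/b]$. All constants are uniform over this segment. Define
\[
s_j=2\Delta\Big(P+\frac j{2b}\Big),\qquad\Sigma=\Big\{s_j+\frac\kappa8l^2:\ j,l\in\Z\Big\}.
\]
The numbers $\Im s_j$ form an arithmetic progression with step $\delta=2\Lambda/b$.

\subsection{The resolvent}

Write $h^{[1]}=\frac\kappa2wh'$. Let $A_\pm$ be the operator $A$ on $L^2(w\,d\theta)$ with the boundary conditions
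\[
h^{[1]}(0)=0,\qquad h(2\pi)=\pm y\,h(0).
\]
Since $w$ and $1/w$ are integrable, this is a regular Sturm--Liouville problem. In particular $h$ and $h^{[1]}$ are continuous on $[0,2\pi]$ whenever $h,Ah\in L^2(w\,d\theta)$, and $|h(0)|\le C(\|h\|+\|Ah\|)$. For $s=2\Delta(P')$, the solution of $Ae_s=se_s$ with $e_s(0)=1$ and $e_s^{[1]}(0)=0$ is
\[
e_s(\theta)={}_2F_1\big(2b(P_0+P'),\,2b(P_0-P');\,2bP_0+\tfrac12;\,\sin^2(\theta/4)\big).
\]
Gauss's summation formula gives $e_s(2\pi)=y(P')$. Hence the resolvent of $A_+$ (resp.\ $A_-$) is meromorphic, with simple poles at the $s_j$ with $j$ even (resp.\ odd) and no other poles.

\begin{lemma}\label{lem:resolvent}
We have
\[
\|(A_\pm-s)^{-1}\|\le\frac C{\dist(s,[0,\infty))}\Big(1+\frac{1+|\Im s|}{\min_j|s-s_j|}\Big).
\]
\end{lemma}
\begin{proof}
Put $d=\dist(s,[0,\infty))$ and $Y=e_s(2\pi)$. Let $R_0$ be the resolvent at $s$ for the conditions $h^{[1]}(0)=h(2\pi)=0$. That problem is self-adjoint and nonnegative, so $\|R_0\|\le1/d$. Let $\tilde e$ solve $A\tilde e=s\tilde e$ with $\tilde e(2\pi)=0$ and $\tilde e^{[1]}(2\pi)=-1$. Then $(R_0h)(0)=Y^{-1}\int\tilde ehw$, and
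\[
(A_\pm-s)^{-1}h=R_0h\pm\frac{y\,e_s}{Y(Y\mp y)}\int_0^{2\pi}\tilde e\,h\,w\,d\theta.
\]
The Wronskian of $e_s$ and $\tilde e$ gives $\tilde e^{[1]}(0)=-Y$. The Wronskian of $e_s$ and $\tilde e(2\pi-\cdot)$ then gives $e_s^{[1]}(2\pi)\,\tilde e(0)=Y^2-1$. Any solution of $Ah=sh$ satisfies
\[
d\,\|h\|^2\le\Big|\tfrac\kappa2\|h'\|^2-s\|h\|^2\Big|=\Big|\big[h^{[1]}\bar h\big]_0^{2\pi}\Big|.
\]
Applying this to $e_s$ and $\tilde e$ yields $d\,\|e_s\|\|\tilde e\|\le|Y|\,|Y^2-1|^{1/2}$. Therefore
\[
\|(A_\pm-s)^{-1}\|\le\frac1d\Big(1+\frac{|y|\,|Y^2-1|^{1/2}}{|Y\mp y|}\Big).
\]
Choose $P'$ with $\Im P'\ge0$. The last fraction is periodic in $P'$ and bounded as $\Im P'\to\infty$. So it is at most $C(1+1/e)$, where $e=|P'-P-\frac j{2b}|$ for the minimizing $j$. If $e<\Lambda/2$, then $|s-s_j|\le Ce(1+|\Im s|)$, because $\Im s=4\Re P'\Im P'$. This gives the lemma.
\end{proof}

We realize $\cA$ on $L^2(w\,d\theta\,d\varphi)$ as a direct sum over the modes $e^{il\varphi}$. It acts as $A_++\frac\kappa8l^2$ for even $l$ and as $A_-+\frac\kappa8l^2$ for odd $l$, in agreement with \eqref{eq:bc}. By Lemma~\ref{lem:resolvent}, the resolvent $R(s)=(\cA-s)^{-1}$ is meromorphic, its poles are simple and lie in $\Sigma$, and
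\begin{equation}\label{eq:R}
\|R(s)\|\le\frac C{|\Im s|}\Big(1+\frac{1+|\Im s|}{\dist(s,\Sigma)}\Big).
\end{equation}

\subsection{Formal solutions and conformal blocks}

A \emph{formal solution} is a series $\sum_{n\ge0}e^{-(\mu+n)t}p_n(t)$, where the $p_n$ are polynomials with coefficients in $\Dom\cA$, that solves both equations \eqref{eq:BPZ} term by term once they are rewritten for $H$.

\begin{lemma}\label{lem:existence}
For each $k\in\Z$ there is a formal solution $\Psi_k$ with $\mu=s_{2k}$ whose coefficients do not depend on $t$. Its leading coefficient is a nonzero multiple of $e_{s_{2k}}$. At $\theta=0$, the corresponding series for $(1-r^2)^{\lambda_2}f$ equals $\cF_{P+k/b}(r^2)$.
\end{lemma}
\begin{proof}
We work first in the coordinates $\zeta_j=e^{iv_j}$. Let $\Delta=s_{2k}/2$, $\Delta_*=\frac{6-\kappa}{2\kappa}$ and $Z=(\zeta_1-\zeta_2)^{-2\Delta_*}$. For $n\in\Z$ put
\[
\mathsf L_n=\sum_j\zeta_j^{n+1}\partial_{\zeta_j}+\Delta_*\Big((n+1)(\zeta_1^n+\zeta_2^n)-2\,\frac{\zeta_1^{n+1}-\zeta_2^{n+1}}{\zeta_1-\zeta_2}\Big).
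\]
This is the Ward operator for two fields of weight $\Delta_*$, conjugated by $Z$. Since $\mathsf L_0e_{2\Delta}=0$, there is a unique function-valued bilinear form $\Phi$ on the Verma module such that
\begin{equation}\label{eq:ward}
\Phi(\mathsf w_0,\mathsf w_0)=e_{2\Delta},\qquad\Phi(L_{-n}\mathsf w',\mathsf w)-\Phi(\mathsf w',L_n\mathsf w)=\mathsf L_n\Phi(\mathsf w',\mathsf w).
\end{equation}
Define the series $f$ by
\[
(1-r^2)^{\lambda_2}f=r^{2(\Delta-\Delta_1-\Delta_2)}\sum_{n,n'\ge0}r^{n+n'}\,\Phi(\mathsf w_{n'},\mathsf w_n).
\]
After multiplication by $r^{2\Delta_2}Z$, this is a six-point block with fields at $\infty,1/r,\zeta_1,\zeta_2,r,0$. The equation $Ae_{2\Delta}=2\Delta e_{2\Delta}$ says that the level two null vector at each $\zeta_j$ has vanishing matrix element between the highest weight vectors. The null vector is primary, so by the Ward identities all its matrix elements vanish. Hence the block solves both BPZ equations~\cite{BPZ84}. These are the martingale equations for a conformally covariant observable of chordal $\SLE_\kappa$, which in our coordinates are \eqref{eq:BPZ}.

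It remains to check the boundary behavior. Consider the smooth functions on $0<\theta<2\pi$ with the following two properties. Near $\theta=0$ they extend smoothly and evenly in $\theta$. Near $\theta=2\pi$ they have the form $h_1+(2\pi-\theta)^{8/\kappa-1}h_2$, with $h_1,h_2$ smooth and even in $2\pi-\theta$. This class contains $e_{2\Delta}$. It is preserved by vector fields $\xi(v_1)\partial_1+\xi(v_2)\partial_2$, and by multiplication by smooth symmetric functions on the torus. So it is preserved by each $\mathsf L_n$, and by each order of the transformation in Lemma~\ref{lem:elliptic}.

On boundary values, $\mathsf L_n$ acts as $\zeta^{n+1}\partial_\zeta$, which kills constants. By \eqref{eq:ward}, the form $\Phi$ therefore equals $\langle\cdot,\cdot\rangle$ at $\theta=0$ and $y\langle\cdot,\cdot\rangle$ at $\theta=2\pi$. This gives the stated value at $\theta=0$ and the condition \eqref{eq:bc}. Functions in the above class that satisfy \eqref{eq:bc} belong to $\Dom\cA$.
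\end{proof}

\begin{lemma}\label{lem:uniqueness}
Every formal solution is a multiple of some $\Psi_k$.
\end{lemma}
\begin{proof}
Suppose $p_0\ne0$. At leading order the equations read $p_0'=(\mu-\cA)p_0$ and $\cD_0p_0=0$. The poles of $R$ are simple, so $p_0$ is a constant eigenvector of $\cA$. It is thus a finite combination of the functions $e^{il\varphi}e_{\mu-\kappa l^2/8}(\theta)$. If a mode $l\ne0$ were present, then by \eqref{eq:difference} its profile would be a multiple of $\sin^{8/\kappa-1}(\theta/2)$. This contradicts $e_s(0)=1$. Hence $\mu=s_{2k}$ for some $k$, and $p_0$ is a multiple of $e_{s_{2k}}$.

Subtract the corresponding multiple of $\Psi_k$. A nonzero remainder would be a formal solution with leading exponent $s_{2k}+n$ for some $n\ge1$. This number is not among the $s_j$, since their imaginary parts are distinct.
\end{proof}

\subsection{Convergence of the expansion}

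\begin{proof}[Proof of Proposition~\ref{prop:expansion}]
Fix $\eps>0$. Let $\chi$ be a smooth function that vanishes for $t\le\eps$ and equals $1$ for $t\ge2\eps$. By Lemma~\ref{lem:BPZ}, there is $\sigma>0$ with $|H|\le Ce^{(\sigma-1)t}$ for $t\ge\eps$. For $\Re s\le-\sigma$, set
\[
\wh H(s)=\int\chi\,H\,e^{st}\,dt,\qquad\wh G(s)=\int\chi\,\rho^{-\lambda_1-\lambda_2}\,G_y\,e^{st}\,dt.
\]
In this half-plane, $\|\wh H(s)\|\le Ce^{\eps\Re s}$.

\medskip\noindent\textbf{Step 1: meromorphic continuation.}
Write $V=\sum_{n\ge1}V_n\rho^n$. Regularity gives $\sum_n\|V_n\|_\infty e^{-\eps n}<\infty$. By \eqref{eq:heat},
\begin{equation}\label{eq:recursion}
(\cA-s)\wh H(s)=\int\chi'\,H\,e^{st}\,dt+\sum_{n\ge1}V_n\,\wh H(s-n)
\end{equation}
in the interior. The right side is bounded, so each Fourier mode $h$ of $\wh H(s)$ has boundary values. Lemma~\ref{lem:neumann} and an integration by parts give $h^{[1]}(0)=0$. Together with \eqref{eq:bc}, this shows that $\wh H(s)\in\Dom\cA$. Applying $R(s)$ to \eqref{eq:recursion} continues $\wh H$ to a meromorphic function on $\C$ with values in $\Dom\cA$. Its poles lie in $\Sigma+\Z_{\ge0}$.

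Fix $s^0$ with $-\sigma-1<\Re s^0\le-\sigma$. Let $M_l$ be the maximum of $1$ and the numbers $e^{-2\eps i}\|\wh H(s^0+i)\|$ for $1\le i\le l$. By \eqref{eq:recursion}, we have $M_l\le M_{l-1}\max(1,C_1\|R(s^0+l)\|)$ for a constant $C_1$. Thus $\|\wh H(s)\|\le Ce^{2\eps\Re s}\,\Pi(s)$ for $\Re s\ge-\sigma$, where
\[
\Pi(s)=\prod_{0\le i<\Re s+\sigma}\max\big(1,\,C_1\|R(s-i)\|\big).
\]
By \eqref{eq:recursion}, the same bound holds for $\cA\wh H(s)$ with an extra factor $1+|s|$.

Now $\rho^{-\lambda_1-\lambda_2}G_y$ is the average over $\varphi$ of $(1-r^2)^{\lambda_2}e^{-S}H$ at $\theta=0$, and the factor multiplying $H$ is regular. Pairing the boundary value with a smooth function of $\varphi$ is a bounded functional on $\Dom\cA$. Expanding the factor in powers of $\rho$, we see that $\wh G$ is meromorphic and
\begin{equation}\label{eq:Ghat}
|\wh G(s)|\le C(1+|s|)\,e^{2\eps\Re s}\,\Pi(s)\qquad\text{for }\Re s\ge-\sigma.
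\end{equation}

\medskip\noindent\textbf{Step 2: the poles.}
Take Laplace transforms in both equations for $H$ and compare principal parts. This shows that the residues of $-e^{-st}\wh H(s)$ in any one class modulo $\Z$ form a formal solution. By Lemma~\ref{lem:uniqueness}, only the classes of the $s_{2k}$ occur, and they give $c_k\Psi_k$ for some constants $c_k$. Hence the poles of $\wh G$ are simple and lie at the points $s_{2k}+2n$, with residues
\begin{equation}\label{eq:residue}
-c_k\,4^{s_{2k}+\lambda_1+\lambda_2}\,B_n(P+k/b).
\end{equation}
Define $c(P+k/b)=c_k$. This is consistent, since $H$ depends on $P$ only through $y$. The function $\wh G$ is jointly holomorphic in $(P,s)$ off $\Sigma+\Z_{\ge0}$. As $P$ varies locally, $s_{2k}$ stays away from the other points of this set. Computing the residue on a small circle shows that $c$ is holomorphic.

\medskip\noindent\textbf{Step 3: horizontal lines.}
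Let $\ell_j$ be the horizontal line midway between $s_j$ and $s_{j+1}$. By \eqref{eq:R}, there are $J$ and $d_0$ such that the following holds on $\ell_j$ for $|j|\ge J$. The norm $\|R(s)\|$ is uniformly bounded, and $C_1\|R(s)\|\le1$ unless $\dist(s,\Sigma)<d_0$. Only a bounded number of the sequences $(s_i+\frac\kappa8l^2)_{l\ge0}$ come within distance $d_0$ of $\ell_j$. Each of them has $O(1+\sqrt x)$ points in any window of length $x$. So $\Pi(s)$ has $O(1+\sqrt{\Re s+\sigma})$ factors larger than $1$. Therefore
\[
|\wh G(s)|\le C(1+|j|)\,e^{4\eps\Re s}\qquad\text{for }s\in\ell_j,\ |j|\ge J,\ \Re s\ge-\sigma.
\]

\medskip\noindent\textbf{Step 4: the strips.}
These lines cut $\{\Re s\ge-\sigma\}$ into half-strips. All but the central one contain a single $s_j$. In each half-strip consider
\[
\Phi(s)=\wh G(s)\,e^{-4\eps s}\prod\sin\pi(s-s_j),
\]
where the product is over those $s_j$ whose height lies in the strip. By Step 2, $\Phi$ is holomorphic within distance $\delta/4$ of the half-strip. By Step 3, it is bounded on the boundary.

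Let $d(s)$ be the distance from $\Im s$ to $\{0\}\cup\{\Im s_j:j\in\Z\}$. Then \eqref{eq:R} and \eqref{eq:Ghat} give $\log|\Phi(s)|\le C(1+|s|)\log(C/d(s))$, with $C$ depending on the strip. The function $\log d$ is locally integrable and $\log|\Phi|$ is subharmonic. Averaging over small disks gives $\log|\Phi(s)|\le C(1+|s|)$. So the Phragm\'en--Lindel\"of principle applies. It gives $|\Phi|\le C(1+|j|)$ in the half-strip at the height of $s_j$, with $C$ independent of $j$.

It follows that the residue \eqref{eq:residue} is at most $C(1+|k|)\,e^{4\eps(\Re s_{2k}+2n)}$ in absolute value. As $\eps$ is arbitrary, this proves \eqref{eq:cB}.

\medskip\noindent\textbf{Step 5: summation.}
Let $\psi$ be smooth with compact support in $(5\eps,\infty)$, and put $\check\psi(s)=\int\psi\,e^{-st}dt$. On $\{\Re s\ge-\sigma\}$ we have $|\check\psi(s)|\le C(1+|s|)^{-4}e^{-5\eps\Re s}$. Parseval's identity gives
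\[
\int\psi\,\rho^{-\lambda_1-\lambda_2}\,G_y\,dt=\frac1{2\pi i}\int_{\Re s=-\sigma}\wh G(s)\,\check\psi(s)\,ds.
\]
By Step 4, we can close the contour to the right in each half-strip. The integrals over the lines $\ell_j$ cancel between neighboring strips and tend to $0$ as $|j|\to\infty$. What remains is the sum over the residues \eqref{eq:residue}. This is the claimed expansion, tested against $\psi$. Both sides of the expansion are continuous in $t$, and $\psi$ and $\eps$ are arbitrary, so it holds for all $t>0$.
\end{proof}

\section{Evaluation of the coefficients: proof of Proposition~\ref{prop:coefficient}}\label{sec:coefficient}

Both $c$ and $D$ are holomorphic in the upper half-plane, so we may take $P\in i(0,\infty)$. Then $y=y(P)>1$ and $\lambda:=-2\Delta(P)>0$, and \eqref{eq:SSW} gives $y\,m(\lambda)=1$. The term $k=0$ dominates in Proposition~\ref{prop:expansion}, so
\begin{equation}\label{eq:leading}
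g(r)=\big(c(P)+o(1)\big)\,r^{\lambda_1+\lambda_2-\lambda}\qquad\text{as }r\to0.
\end{equation}
We write $\propto$ for equality up to a nonzero factor that depends only on $\kappa$.

\begin{lemma}\label{lem:sphere}
We have $c(P)\propto M(\lambda_1,\lambda_2,\lambda)\,\sin(2\pi P/b)\cot(2\pi bP)$.
\end{lemma}

\begin{lemma}\label{lem:normalization}
If $\lambda_1=\lambda$ and $\lambda_2=0$, then $c(P)=1/y(P)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:coefficient} given Lemmas~\ref{lem:sphere} and~\ref{lem:normalization}]
Since $\frac Q2+P_0=\frac1b$ and $\frac Q2-P_0=b$,
\begin{equation}\label{eq:special}
\Gamma_b(\tfrac Q2\pm P\pm P_0\pm P)=\Gamma_b(b)^2\,\Gamma_b(\tfrac1b)^2\,\Gamma_b(b\pm2P)\,\Gamma_b(\tfrac1b\pm2P).
\end{equation}
Apply the two lemmas and Theorem~\ref{thm:DOZZ} with $(\lambda_1,\lambda_2)=(\lambda,0)$. Using \eqref{eq:sine} and \eqref{eq:special}, we find
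\[
\frac1{y(P)}\propto\frac{\ell(\lambda)^2\,y(P)}{\Gamma_b(b\pm2P)^2}.
\]
Hence $\ell(\lambda)\propto\Gamma_b(b\pm2P)/y(P)$, as an identity of meromorphic functions. Insert this into Theorem~\ref{thm:DOZZ} and Lemma~\ref{lem:sphere}, and use \eqref{eq:sine} again. We get $c\propto D$ for all $\lambda_1,\lambda_2\ge0$. By \eqref{eq:special}, we have $D(P)=1/y(P)$ when $(P_1,P_2)=(P,P_0)$. Lemma~\ref{lem:normalization} then shows that the constant is $1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normalization}]
Let $\Omega_l$ be as in the proof of Lemma~\ref{lem:moment}. Then $y^l\CR(\Omega_l,0)^\lambda$ is a martingale, and $N+1$ is a stopping time. The stopped martingale is dominated by $y^{N+1}$, which is integrable. Optional stopping gives $yG_y(r)=1$, and we conclude by \eqref{eq:leading}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sphere}]
In the full-plane $\CLE_\kappa$, let $\eta^1,\eta^2,\dots$ be the loops surrounding both $0$ and $1$, listed from the inside. Thus $\eta^1=\eta_3$. For $\mu>\lambda$, set
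\[
J(\mu)=\E\Big[\sum_{l\ge1}y^{l-1}\,\CR(\eta^l,\infty)^\mu\,\CR(\eta_1,0)^{\lambda_1}\,\CR(\eta_2,1)^{\lambda_2}\Big].
\]
We find the limit of $(\mu-\lambda)J(\mu)$ as $\mu\downarrow\lambda$ in two ways.

First apply the Markov property in the unbounded component of the complement of $\eta^l$. It shows that each term is $y\,m(\mu)$ times the previous one. Hence $J(\mu)=M(\lambda_1,\lambda_2,\mu)/(1-y\,m(\mu))$, and
\begin{equation}\label{eq:outside}
(\mu-\lambda)J(\mu)\to M(\lambda_1,\lambda_2,\lambda)\,\frac{m(\lambda)}{-m'(\lambda)}=M(\lambda_1,\lambda_2,\lambda)\,\frac{2P\cot(2\pi bP)}{\pi b}.
\end{equation}

Next apply the Markov property in the bounded components. Let $\eta$ surround $0$ and $1$, let $\Omega$ be its complementary component containing $0$, and let $R=\CR(\eta,0)$. Then $J(\mu)$ is the integral of $(e^{-\vartheta}/R)^\mu\,x(\eta)$ against the intensity measure of such loops. Here $x(\eta)$ is the conditional expectation of the remaining factors. If $1\notin\Omega$, then $x(\eta)\le4^{\lambda_1+\lambda_2}$. If $1\in\Omega$, then
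\[
x(\eta)=R^{\lambda_1}\,\CR(\Omega,1)^{\lambda_2}\,g(r),
\]
where $(\Omega,0,1)$ is conformally equivalent to $(\D,0,r)$.

Fix $R_0$ and consider the loops with $R\le R_0$. The Koebe estimates bound $r$ from below and $\CR(\Omega,1)$ from above, so $x(\eta)$ is bounded by Lemma~\ref{lem:BPZ}. Since $\eta$ surrounds $0$ and $1$, we also have $e^{-\vartheta}/R\le4$. These loops therefore have mass at most $C\,\E[\vartheta+\log(4R_0)]$, which is finite by Theorem~\ref{thm:KW}. Their contribution to $J(\mu)$ stays bounded as $\mu\downarrow\lambda$.

As $R\to\infty$, Koebe distortion gives $1\in\Omega$, $rR\to1$ and $\CR(\Omega,1)/R\to1$, uniformly in the shape. By \eqref{eq:leading}, we get $x(\eta)=(c(P)+o(1))R^\lambda$. Integrating against $dR/R$ and using Theorem~\ref{thm:KW},
\[
\lim_{\mu\downarrow\lambda}\,(\mu-\lambda)J(\mu)\propto c(P)\,\E[e^{-\lambda\vartheta}]\propto\frac{c(P)\,P}{\sin(2\pi P/b)}.
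\]
Comparing with \eqref{eq:outside} proves the lemma.
\end{proof}

\begin{thebibliography}{DJNRS26}
\small
\bibitem[ACSWa]{ACSWa} M.~Ang, G.~Cai, X.~Sun and B.~Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.
\bibitem[ACSWb]{ACSWb} M.~Ang, G.~Cai, X.~Sun and B.~Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.
\bibitem[AN63]{AN63} S.~Agmon and L.~Nirenberg. Properties of solutions of ordinary differential equations in Banach space. \emph{Comm. Pure Appl. Math.} 16, 1963.
\bibitem[BJ24]{BJ24} G.~Baverez and A.~Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. Preprint, 2024.
\bibitem[BPZ84]{BPZ84} A.~Belavin, A.~Polyakov and A.~Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. \emph{Nuclear Phys. B} 241, 1984.
\bibitem[Cai26]{Cai26} G.~Cai. Boundary four-point connectivities of conformal loop ensembles. arXiv:2603.28161.
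\bibitem[CB26]{CB26} Conformal bootstrap for Conformal Loop Ensembles. Preprint, arXiv:2612.41188.
\bibitem[DJNRS26]{DJNRS26} M.~Downing, J.~L.~Jacobsen, R.~Nivesvivat, S.~Ribault and H.~Saleur. Preprint, 2026. The prediction is quoted here from~\cite[Section 1.1]{JSW26}.
\bibitem[DJNS26]{DJNS26} M.~Downing, J.~L.~Jacobsen, R.~Nivesvivat and H.~Saleur. Two-point functions in boundary loop models. arXiv:2602.12000.
\bibitem[Dub15]{Dub15} J.~Dub\'edat. SLE and Virasoro representations: localization. \emph{Comm. Math. Phys.} 336, 2015.
\bibitem[Dub19]{Dub19} J.~Dub\'edat. Double dimers, conformal loop ensembles and isomonodromic deformations. \emph{J. Eur. Math. Soc.} 21, 2019.
\bibitem[FLNO09]{FLNO09} V.~Fateev, A.~Litvinov, A.~Neveu and E.~Onofri. A differential equation for a four-point correlation function in Liouville field theory and elliptic conformal blocks. \emph{J. Phys. A} 42, 2009.
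\bibitem[GIL12]{GIL12} O.~Gamayun, N.~Iorgov and O.~Lisovyy. Conformal field theory of Painlev\'e VI. \emph{J. High Energy Phys.}, 2012.
\bibitem[GMQ21]{GMQ21} E.~Gwynne, J.~Miller and W.~Qian. Conformal invariance of $\CLE_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.}, 2021.
\bibitem[JSW26]{JSW26} S.~Jin, X.~Sun and B.~Wu. Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT. arXiv:2611.27767.
\bibitem[KV26]{KV26} A.~Karrila and L.~Viitasaari. Smoothness of martingale observables and generalized Feynman--Kac formulas. arXiv:2601.10539.
\bibitem[KW16]{KW16} A.~Kemppainen and W.~Werner. The nested simple conformal loop ensembles in the Riemann sphere. \emph{Probab. Theory Related Fields} 165, 2016.
\bibitem[LeF26]{LeF26} B.~Le~Floch. Convergence of Nekrasov instanton sum with adjoint matter. arXiv:2602.19425.
\bibitem[LSW02]{LSW02} G.~Lawler, O.~Schramm and W.~Werner. One-arm exponent for critical 2D percolation. \emph{Electron. J. Probab.} 7, 2002.
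\bibitem[MS16]{MS16} J.~Miller and S.~Sheffield. Imaginary geometry III: reversibility of $\SLE_\kappa$ for $\kappa\in(4,8)$. \emph{Ann. of Math.} 184, 2016.
\bibitem[MSc22]{MSc22} J.~Miller and L.~Schoug. Existence and uniqueness of the conformally covariant volume measure on conformal loop ensembles. Preprint, 2022.
\bibitem[MSW17]{MSW17} J.~Miller, S.~Sheffield and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5, 2017.
\bibitem[MW18]{MW18} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362, 2018.
\bibitem[RS15]{RS15} S.~Ribault and R.~Santachiara. Liouville theory with a central charge less than one. \emph{J. High Energy Phys.}, 2015.
\bibitem[ScW05]{ScW05} O.~Schramm and D.~B.~Wilson. SLE coordinate changes. \emph{New York J. Math.} 11, 2005.
\bibitem[She09]{She09} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.
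\bibitem[ShW12]{ShW12} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.
\bibitem[SSW09]{SSW09} O.~Schramm, S.~Sheffield and D.~B.~Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288, 2009.
\bibitem[Zam87]{Zam87} Al.~Zamolodchikov. Conformal symmetry in two-dimensional space: recursion representation of conformal block. \emph{Theoret. and Math. Phys.} 73, 1987.
\bibitem[Zha08]{Zha08} D.~Zhan. Reversibility of chordal SLE. \emph{Ann. Probab.} 36, 2008.
\end{thebibliography}

\end{document}
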